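\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{noitemsep}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cl}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hb}{\overline{\mathbf{H}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\rote}{\operatorname{rot}_{\mathrm{erg}}}
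\newcommand{\inte}{\operatorname{int}}

\title[Specification and counting for surface homeomorphisms]{Specification and counting of periodic orbits for surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any homeomorphism isotopic to the identity of a closed orientable surface of genus at least $2$. We prove that the number of free homotopy classes of $n$-periodic orbits of $f$ is either $O(n)$ or comparable to $e^{hn}/n$, and that the exponent $h$ depends continuously on $f$ in the $C^0$ topology.

Both results come from a specification property in homotopy, which holds on every chaotic class. We also obtain a sharp higher genus form of Franks' realization theorem, and give a negative answer to a question of Guih\'eneuf about periods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Margulis and Bowen \cite{Mar,Bow}, the number of closed orbits of length at most $t$ of a hyperbolic flow has order $e^{ht}/t$. This article shows that the same law governs the homeomorphisms isotopic to the identity of a closed hyperbolic surface, once periodic orbits are counted up to free homotopy. No smoothness, recurrence or invariant area is assumed.

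Guih\'eneuf \cite{Gui} proposed to view the chaotic classes of Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL} as rotational analogues of hyperbolic sets. He built in each class a network of horseshoes that approximates its rotation vectors, and so describes displacements over time $n$ up to an error $o(n)$. We prove that a single horseshoe codes them with a \emph{bounded} error, both in time and in the fundamental group. This is the precision that counting arguments require.

\subsection*{Framework}

Throughout, $S$ is a closed orientable surface of genus at least $2$ with a hyperbolic metric $d$. Its universal cover is $\wt S$, its deck group is $\G$, and $\Hb=\wt S\cup\partial\wt S$. The homeomorphisms isotopic to the identity form the group $\Homeo_0(S)$. For $f\in\Homeo_0(S)$, we write $F$ for the lift that commutes with $\G$, extended by the identity to $\partial\wt S$. The \emph{trajectory} of an orbit segment $z,\dots,f^n(z)$ is the projection of a path from a lift $x$ of $z$ to $F^n(x)$. It is defined up to homotopy.

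Choose a measurable map $\Psi:\wt S\to H_1(S,\R)$, bounded on bounded sets, such that $\Psi(gx)=\Psi(x)+[g]$ for $g\in\G$. The \emph{rotation set} $\rot(f)$ consists of the limits of sequences $(\Psi(F^{n_k}x_k)-\Psi(x_k))/n_k$ with $n_k\to\infty$. The \emph{ergodic rotation set} $\rote(f)$ consists of the integrals of $\Psi\circ F-\Psi$ against ergodic measures.

A typical orbit of an ergodic measure either moves at zero speed in $\wt S$, or follows a \emph{tracking geodesic}. The measures of positive speed are grouped into classes, by identifying two measures when their tracking geodesics cross or have the same closure in $T^1S$. The classes in which a crossing occurs are called \emph{chaotic} and denoted $(\cl_i)_{i\in I_{\mathrm h}}$. Each one fills an open subsurface $S_i$. Details are recalled in Theorem~\ref{ThClasses}. There is a chaotic class if and only if the trajectory of some periodic orbit is freely homotopic to a closed geodesic with a transverse self-intersection \cite[Proposition~2.5]{Gui}.

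\subsection*{Counting periodic orbits}

Let $N_n(f)$ be the number of free homotopy classes of the trajectories of length $n$ of fixed points of $f^n$. It is the number of conjugacy classes of elements $g\in\G$ such that $F^n(x)=gx$ for some $x\in\wt S$, and also the number of nonempty Nielsen classes of $f^n$. All these classes but one have index zero, so Nielsen theory does not detect them.

Take a closed ball $D\subset\wt S$ with $\G D=\wt S$, and put
\[\cD_n=\{g\in\G\mid F^n(D)\cap gD\neq\emptyset\}.\]
As $\cD_{n+m}\subset\cD_n\cD_m$, we can define the \emph{rotational entropy}
\begin{equation}\label{EqDefH}
h(f)=\lim_{n\to\infty}\frac1n\log\#\cD_n=\inf_{n\ge1}\frac1n\log\#\cD_n .
\end{equation}
It is finite and does not depend on $D$.

\begin{theo}\label{ThCount}
Let $f\in\Homeo_0(S)$.
\begin{enumerate}
\item If $f$ has no chaotic class, then $h(f)=0$ and $N_n(f)=O(n)$.
\item Otherwise $h(f)>0$, and there is $C>0$ such that for every large enough $n$,
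\[\frac1C\,\frac{e^{nh(f)}}{n}\ \le\ N_n(f)\ \le\ C\,\frac{e^{nh(f)}}{n}.\]
\end{enumerate}
\end{theo}

\begin{theo}\label{ThCont}
The function $h$ is continuous on $\Homeo_0(S)$ for the $C^0$ topology, and $h(f)\le h_{\mathrm{top}}(f)$.
\end{theo}

The topological entropy itself is not $C^0$ continuous. Its continuity, and precise counts of periodic points, are known for $C^\infty$ surface diffeomorphisms \cite{Kat,New,LiT}. For homeomorphisms isotopic to the identity, forcing theory gives exponential lower bounds on the number of homotopy classes: see Guih\'eneuf and Militon \cite{GM}, and Chor and Meiwes \cite{CM}, who estimate the growth rate from the self-intersections of one orbit. The closest result we know is due to Carrasco, Rodriguez-Hertz, Rodriguez-Hertz and Ures \cite{CRRU} and concerns pseudo-Anosov isotopy classes. For $C^{1+\alpha}$ diffeomorphisms in such a class, they identify the exponential growth rate of nonempty Nielsen classes with the entropy of a quotient, which they show to be $C^0$ continuous at these maps.

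Theorem~\ref{ThCount} gives the order of $N_n(f)$. We do not know whether the sequence $ne^{-nh(f)}N_n(f)$ converges.

\subsection*{Dynamics on chaotic classes}

Let $[w,w']$ be a nontrivial geodesic segment of $\wt S$, and project $\wt S$ orthogonally on the oriented geodesic that contains it. An orbit segment $x,\dots,F^n(x)$ \emph{$L$-covers} $[w,w']$ if $x$ projects at distance at least $L$ before $w$, and $F^n(x)$ projects at distance at least $L$ after $w'$. Nothing is asked of the intermediate points. We use the same word for the images in $S$.

\begin{theo}[Specification]\label{ThSpec}
Let $f\in\Homeo_0(S)$, let $i\in I_{\mathrm h}$ and let $E\subset S_i$ be compact. There exist $L>0$ and $m\in\N$ with the following property. Let $\sigma_1,\dots,\sigma_k$ be geodesic segments of $S_i$ with endpoints in $E$, where $\sigma_j$ is $L$-covered by an orbit segment of length $n_j$. Then for every $n\ge\sum_j(n_j+m)$, there is a fixed point of $f^n$ whose trajectory is freely homotopic to a loop
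\[\sigma_1\delta_1\sigma_2\delta_2\cdots\sigma_k\delta_k\]
in which the paths $\delta_j$ have length at most $L$.

If $S_i=S$, the conclusion also holds when the $\sigma_j$ are the trajectories of arbitrary orbit segments of lengths $n_j$.
\end{theo}

Guih\'eneuf and Tal \cite[Corollary~4.10]{GuT} close a piece of an orbit that crosses many lifts of a non-simple tracking geodesic; see \cite{Gui,Gui2} for applications. Their piece is selected by the proof, along the transverse trajectory. In Theorem~\ref{ThSpec} it is prescribed on the geodesic. This is what allows us to tell the resulting periodic orbits apart.

\subsection*{Periods}

On the torus, a vector $p/q$ interior to the rotation set is realized by a fixed point of $f^q$ \cite{Fra}. This fails in higher genus. Denote by $\rho_i$ the set of rotation vectors of the measures of $\cl_i$. The vectors $p/q$ of a given polytope inside the relative interior of $\rho_i$ are realized with period at most $Mq$, where $M$ depends on the polytope \cite{GGL}. Guih\'eneuf asks in \cite[Section~1]{Gui} whether a single $M$ works for all of $\rho_i$. The answer is negative, and we determine the correct bound when $\rote(f)$ has nonempty interior.

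\begin{theo}\label{ThPeriods}\leavevmode
\begin{enumerate}
\item If $\rote(f)$ has nonempty interior, there is $C>0$ with the following property. For all $n\ge1$ and $p\in H_1(S,\Z)$ with $B(p,C)\subset n\rot(f)$, some fixed point of $f^n$ has rotation vector $p/n$. In particular, each $p/q\in\inte\rot(f)$ is realized with period at most
\[q+\frac{C}{d(p/q,\partial\rot(f))}.\]
\item There exist $f\in\Homeo_0(S)$, $c>0$, a chaotic class with $\inte\rho_i\ne\emptyset$, and rational vectors $p_k/q_k\in\inte\rho_i$ with the following property. The distances $d_k=d(p_k/q_k,\partial\rot(f))$ satisfy $q_kd_k\to0$, and every periodic orbit of rotation vector $p_k/q_k$ has period at least $c/d_k$.
\end{enumerate}
\end{theo}

\subsection*{Tools}

Forcing theory enters only through known results, which provide one horseshoe in each chaotic class (Proposition~\ref{PropInput}). From its rectangles we build barriers that separate $\wt S$. Barriers made of stable and unstable pieces also appear in \cite{AJ,GT}. A continuum stretched across a barrier must traverse one of the rectangles, but possibly one that is very far away. The main new step, Lemma~\ref{LemKey}, removes this loss of control by an induction on time.

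The counting then follows the scheme of Bowen \cite{Bow} and of Coornaert and Knieper \cite{CK}. The proof of Theorem~\ref{ThPeriods} borrows from Burago \cite{Bur} the idea of cutting boundedly many arcs out of a long path.

\section{Preliminaries}

The letter $C$ denotes constants that may change from line to line.

\subsection{Hyperbolic geometry and plane topology}

Given a base point $o\in\wt S$, we put $|g|=d(o,go)$ and view $\Hb$ as the Euclidean unit disc centred at $o$. An element $g\ne1$ of $\G$ has a translation length $\ell(g)$, a repelling point $g^-$ and an attracting point $g^+$. A \emph{half-plane} is the closure in $\Hb$ of one side of a geodesic. Interiors and neighbourhoods of subsets of $\Hb$ are taken in $\Hb$. We use the following classical facts.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Two continua of $\Hb$ that contain linked pairs of boundary points intersect. A closed subset of $[0,1]^2$ contains a continuum joining top to bottom if and only if it meets every continuum joining left to right.
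\item\label{P2} For each $\delta>0$, all but finitely many $g\in\G$ map the complement of the Euclidean $\delta$-ball about $g^{-1}o$ into the Euclidean $\delta$-ball about $go$.
\item\label{P3} The geodesic segments joining two disjoint half-planes meet a fixed compact subset of $\wt S$. The nearest point projection $\pi$ on a closed convex set is $1$-Lipschitz. If $d(\pi x,\pi y)$ exceeds a universal constant, then $[x,y]$ passes at universally bounded distance from $\pi x$ and then from $\pi y$.
\item\label{P4} At most $Ce^s$ elements of $\G$ satisfy $|g|\le s$. Among them, the number of those for which $D$ and $gD$ meet a common lift of some simple complete geodesic is bounded by a polynomial in $s$ \cite{BS}.
\end{enumerate}

\subsection{Chaotic classes}

The next statement gathers results of \cite{GGL} (Theorems~A, B, F, Theorem~5.8 and Section~6.2). See also Sections~1 and 2.2 of \cite{Gui}, and the proof of Proposition~4.17 there.

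\begin{theorem}\label{ThClasses}
Let $f\in\Homeo_0(S)$.
\begin{enumerate}
\item Let $\mu$ be ergodic and let $x$ lift a $\mu$-typical point. Either $d(x,F^nx)=o(n)$, or $d(F^nx,\wt\gamma(n\vartheta_\mu))=o(n)$, where $\vartheta_\mu>0$ and $\wt\gamma$ lifts the tracking geodesic.
\item There are finitely many classes. In a class that is not chaotic, the tracking geodesics are simple and all have the same closure.
\item For $i\in I_{\mathrm h}$, the tracking geodesics of finitely many periodic orbits of $\cl_i$ fill a connected open subsurface $S_i$ bounded by closed geodesics. It contains the tracking geodesics of the typical points of all measures of $\cl_i$.
\item If the tracking geodesics of two periodic orbits of $\cl_i$ cross, there is a periodic orbit of $\cl_i$ whose tracking geodesic has a lift arbitrarily close to a lift of the first, and a lift arbitrarily close to a lift of the second.
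\item The set $\rote(f)$ is the union of the $\rho_i$, $i\in I_{\mathrm h}$, and of a subset of finitely many lines. Each $\overline{\rho_i}$ is convex, lies in the image of $H_1(S_i,\R)$, and has the same relative interior as $\rho_i$.
\end{enumerate}
\end{theorem}

Let $X_i\subset\wt S$ be the closure of a component of the preimage of $S_i$. It is convex, and its stabilizer $\G_i$ acts cocompactly on it. Let $X_i^\varepsilon$ be the set of points of $X_i$ at distance at least $\varepsilon$ from $\partial X_i$; it is all of $\wt S$ if $S_i=S$. We always take $\varepsilon>0$ so small that $X_i^\varepsilon\neq\emptyset$ and that distinct components of $\partial X_i$ are more than $2\varepsilon$ apart.

We also need the horseshoes of Le Calvez and Tal \cite[Theorem~M]{LT}, in the form given in \cite[Lemma~2.6, Theorem~3.11 and Section~4.1]{Gui}. They live in the universal cover of the domain of a maximal isotopy. This cover maps to $\wt S$, and $F$ lifts to a map $\wh f$ on it.

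\begin{theorem}\label{ThHorse}
Let $\wt\beta$ lift a non-simple tracking geodesic of a periodic orbit. There exist $T\in\G$ with axis arbitrarily close to $\wt\beta$, a covering automorphism $\wh T$ above $T$, an integer $q\ge1$ and a rectangle $R$ such that $\wh f^q(R)$ has Markovian intersections with $\wh TR$ and $\wh T^2R$.
\end{theorem}

This means the following, for $j=1,2$. There is a chart in which $\wh T^jR=[0,1]^2$, and in which the image by $\wh f^q$ of some horizontal subrectangle of $R$ lies in $\{y<0\}\cup[0,1]^2\cup\{y>1\}$, with one horizontal side in $\{y<0\}$ and the other in $\{y>1\}$. In the construction, this image also misses the vertical sides of $\wh T^jR$. Indeed, these sides lie on Brouwer lines, and $R$ lies in the closed right side of these lines, which $\wh f$ maps into the open right side.

\subsection{Boxes}

The image of $R$ in $\wt S$ need not be embedded. We therefore use a weak form of Markovian intersection, adapted from \cite{KY,PZ}.

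\begin{definition}
A \emph{box} is a continuous map $r:[0,1]^2\to\wt S$. A \emph{vertical} (resp.\ \emph{horizontal}) of $r$ is the image of a continuum joining top to bottom (resp.\ left to right). A closed set \emph{traverses} $r$ if it contains a vertical of $r$. We write $r\xrightarrow{n}r'$ if $F^n(v)$ traverses $r'$ for every vertical $v$ of $r$.
\end{definition}

By \ref{P1}, a closed set traverses $r$ if and only if it meets every horizontal of $r$. Hence $r\xrightarrow{n}r'$ means that $F^n(v)\cap\eta\neq\emptyset$ for every vertical $v$ of $r$ and every horizontal $\eta$ of $r'$. Equivalently, each such $F^{-n}(\eta)$ contains a horizontal of $r$. These relations are invariant under $\G$, and they can be composed.

\begin{lemma}\label{LemBrouwer}
Let $r$ be a box with image $B$, and suppose that $r\xrightarrow{n}gr$, with $g\in\G$. Then $r$ has a vertical $v$ such that $F^{-kn}(v)\subset g^{-k}B$ for all $k\ge0$. Moreover, $F^n(x)=gx$ for some $x\in\wt S$.
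\end{lemma}

\begin{proof}
Put $\Phi=g^{-1}F^n$ and choose verticals $v_k$ of $r$ with $v_{k+1}\subset\Phi(v_k)$. Then $\Phi^{-j}(v_k)\subset B$ for $0\le j\le k$. A Hausdorff limit of the corresponding continua of $[0,1]^2$ gives $v$. Thus the orientation preserving plane homeomorphism $\Phi$ has a bounded backward orbit. It has a fixed point by Brouwer's theorem \cite{Bro}.
\end{proof}

\begin{prop}\label{PropInput}
Let $i\in I_{\mathrm h}$ and $\varepsilon>0$. There exist $T\in\G_i$, with axis $\gamma\subset X_i$, an integer $q\ge1$ and a box $r$ such that:
\begin{enumerate}
\item $r\xrightarrow{q}Tr$ and $r\xrightarrow{q}T^2r$, for $f$ and for every homeomorphism close to $f$;
\item the geodesic $\gamma$, and every geodesic that meets $X_i^\varepsilon$, crosses $c\gamma$ for some $c\in\G_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the finite filling family of Theorem~\ref{ThClasses}(3). It cuts $S_i$ into discs and boundary collars. So every geodesic that meets $X_i^\varepsilon$ crosses a lift of this family contained in $X_i$. By compactness, a finite set $\mathcal L$ of such lifts suffices for the geodesics that meet a compact fundamental set of $X_i^\varepsilon$. We include two crossing lifts in $\mathcal L$. Both properties of $\mathcal L$ persist when its elements are slightly moved.

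The union of the family is connected. Applying Theorem~\ref{ThClasses}(4) repeatedly, we get one periodic orbit whose tracking geodesic has a lift close to each element of $\mathcal L$. This geodesic is not simple. Theorem~\ref{ThHorse} then gives $T$, $q$ and $R$, such that each element of $\mathcal L$ is close to a translate of the axis $\gamma$ of $T$. We can assume that $\gamma$ itself is one of these translates.

Let $r$ be the projection of $R$ to $\wt S$. The Markovian intersections give (1) for $f$. If $f'$ is close to $f$, then $F'^q\circ r$ has a lift close to $\wh f^q|_R$. The conditions described after Theorem~\ref{ThHorse} are open, because the vertical sides are missed. So (1) holds for $f'$ too.

By Lemma~\ref{LemBrouwer}, $\gamma$ lifts the tracking geodesic of a periodic orbit. A translate of $\gamma$ crosses an element of $\mathcal L$, so this orbit belongs to $\cl_i$. The translates of $\gamma$ considered above meet the interior of $X_i$, hence lie in it. Therefore $T\in\G_i$, these translates are $\G_i$-translates, and (2) follows.
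\end{proof}

\section{Specification in chaotic classes}\label{SecSpec}

Fix $i$, $\varepsilon$ and $(T,q,r)$ as in Proposition~\ref{PropInput}, and fix $\kappa>\sup_xd(x,Fx)$. Let $B$ be the image of $r$. Choose $o$ on $\gamma$, and let $\gamma^-$ be the ray from $o$ to $T^-$.

Let $\cU$ be a neighbourhood of $f$ on which Proposition~\ref{PropInput}(1) and the bound $\kappa$ hold. These are the only properties of the map used below. Hence \emph{the lemmas and propositions of this section hold for all elements of $\cU$, with the same constants, half-planes and deck transformations}.

Put
\[\cP_n=\{g\in\G_i\mid r\xrightarrow{n}gr\}.\]
Then $\cP_n\cP_m\subset\cP_{n+m}$. In particular $T^j\in\cP_{mq}$ whenever $m\le j\le2m$. If $|j|\le J$ and $0\le l\le J$, then $4J-l\le5J-j\le2(4J-l)$. So for such $j$ and $l$, and any closed set $K$,
\begin{equation}\label{EqSync}
F^{lq}(K)\text{ traverses }T^jr\quad\Longrightarrow\quad F^{4Jq}(K)\text{ traverses }T^{5J}r.
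\end{equation}

\subsection{Barriers}

\begin{lemma}\label{LemConnector}
Let $a,a'\in\G$ satisfy $ar\xrightarrow{mq}a'r$. There is a continuum $\zeta$ that traverses both $ar$ and $a'r$, has diameter at most $C(m)$, and whose iterates $F^{-n}(\zeta)$, $n\ge0$, lie within distance $C(m)$ of $a\gamma^-$.
\end{lemma}

\begin{proof}
We have $aT^{-2m}r\xrightarrow{2mq}ar$, and also $aT^{-2m}r\xrightarrow{mq}ar\xrightarrow{mq}a'r$. Take $\zeta=F^{2mq}(aT^{-2m}v)$, where $v$ is given by Lemma~\ref{LemBrouwer} for $r\xrightarrow{q}Tr$.
\end{proof}

A \emph{barrier} consists of the following data:
\begin{itemize}
\item boxes $(c_kr)_{k\in\Z}$, with $c_k\in\G$, such that $c_ko$ tends to distinct points $\xi_\pm\in\partial\wt S$ as $k\to\pm\infty$; these points are the \emph{ends};
\item continua $\zeta_k$ of uniformly bounded diameter, where $\zeta_k$ traverses $c_kr$ and $c_{k+1}r$;
\item a compact set $Z\subset\Hb$, the \emph{support}, that contains all $c_kB$ and all $F^{-n}(\zeta_k)$ with $n\ge0$, and satisfies $Z\cap\partial\wt S=\{\xi_-,\xi_+\}$.
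\end{itemize}
It \emph{separates} two half-planes $U$ and $V$ if they miss $Z$ and meet different components of $\partial\wt S\setminus\{\xi_-,\xi_+\}$. For example, by Lemma~\ref{LemConnector} the boxes $T^kr$ form a barrier with ends $T^\pm$.

\begin{lemma}\label{LemBarrier}
Suppose that a barrier separates $U$ and $V$. Let $K\subset U$ be a continuum and let $n\ge0$. If $F^n(K)$ meets both $U$ and $V$, then it traverses a box of the barrier.
\end{lemma}

\begin{proof}
Otherwise each $c_kr$ has a horizontal $\eta_k$ disjoint from $F^n(K)$. The continuum $\zeta_k$ meets $\eta_k$ and $\eta_{k+1}$. It misses $F^n(K)$, because $F^{-n}(\zeta_k)\subset Z$. The ends are fixed and lie outside $K$, so they also miss $F^n(K)$. Hence $\{\xi_-,\xi_+\}\cup\bigcup_k(\eta_k\cup\zeta_k)$ is a continuum disjoint from the continuum $U\cup F^n(K)\cup V$. This contradicts \ref{P1}.
\end{proof}

\begin{lemma}\label{LemTurn}
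If $c\in\G_i$ and $c\gamma$ crosses $\gamma$, then $cT^{-k}r\xrightarrow{mq}T^lr$ for some $k,l,m\ge1$.
\end{lemma}

\begin{proof}
Take half-plane neighbourhoods $U$ of $cT^-$ and $V$ of $cT^+$ that are separated by the barrier $(T^jr)_j$. Take $s\ge1$ such that $cT^{-j}B\subset U$ and $cT^jB\subset V$ for $j\ge s$. Let $K$ be a vertical of $cT^{-5s}r$. Then $F^{4sq}(K)$ traverses $cT^{-s}r$ and $cT^sr$. By Lemma~\ref{LemBarrier} it traverses some $T^jr$. It lies within distance $4sq\kappa$ of $cT^{-5s}B$, so $|j|\le J$ for some $J\ge1$ independent of $K$. We conclude by \eqref{EqSync}.
\end{proof}

Call $a\in\G_i$ a \emph{feeder} if, for some $m\ge1$, the relation $ar\xrightarrow{mq}r$ holds throughout $\cU$. Feeders form a semigroup that contains $T^{-1}$. If $c\gamma$ crosses $\gamma$ from left to right, then $c^{-1}\gamma$ crosses $\gamma$ from right to left. Apply Lemma~\ref{LemTurn} to $c$ and to $c^{-1}$. We get two feeders $a_1,a_2$ such that $a_1\gamma$ and $a_2\gamma$ cross $\gamma$, and such that $a_1T^-$ and $a_2T^-$ lie on opposite sides of $\gamma$.

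If $a,a'$ are feeders with $aT^-\ne a'T^-$, then by Lemma~\ref{LemConnector} the boxes
\[\cdots\to aT^{-1}r\to ar\to r\leftarrow a'r\leftarrow a'T^{-1}r\leftarrow\cdots\]
form a barrier $\mathcal B(a,a')$. Its ends are $aT^-$ and $a'T^-$, and its support is the closure of a uniform neighbourhood of $a\gamma^-\cup a'\gamma^-$.

\subsection{Capture in bounded time}

Every box of $\mathcal B(a,a')$ leads to $r$, but the time this takes is unbounded. The next lemma gets around this. The idea is that a continuum which meets a remote box had already passed a smaller copy of the barrier some time earlier. The time gained pays for the trip back to $r$.

\begin{lemma}\label{LemKey}
For every neighbourhood $O$ of $T^-$, there exist a neighbourhood $W$ of $T^-$ and $J\in\N$ with the following property. Let $K\subset\Hb\setminus O$ be a continuum, none of whose forward iterates is contained in $O$. If $n\ge0$ and $F^n(K)$ meets $W$, then $F^{n+lq}(K)$ traverses $r$ for some $0\le l\le J$.
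\end{lemma}

\begin{proof}
Shrinking $O$, we assume that its complement is a half-plane $U$ with $T^+\in\inte U$. Take $s\ge1$ so large that the barrier $\mathcal B=T^{-s}\mathcal B(a_1,a_2)$ has its support in $O$. Its ends lie on opposite sides of $\gamma$. So $\mathcal B$ separates $U$ from a small half-plane neighbourhood $W\subset O$ of $T^-$.

As $k\to\infty$, the set $T^{-s}a_jT^{-k}\overline O$ shrinks to an end of $\mathcal B$. So we can fix $k$ such that the feeders $b_j=T^{-s}a_jT^{-k}$, $j=1,2$, satisfy
\[b_jO\subset O.\]
Let $m_j\ge1$ be such that $b_jr\xrightarrow{m_jq}r$. Call a box of $\mathcal B$ \emph{remote} if, for some $j$, the $\kappa m_jq$-neighbourhood of its image lies in $b_jW$. Only finitely many boxes of $\mathcal B$ are not remote, and each is the image of $r$ by a feeder. Choose $J$ such that each of them satisfies $\cdot\xrightarrow{lq}r$ for some $l\le J$.

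We argue by strong induction on $n$, for all $K$ at once. By Lemma~\ref{LemBarrier}, $F^n(K)$ traverses a box of $\mathcal B$. If this box is not remote, we are done.

If it is remote, then for some $j$ the set $F^{n-t}(K)$ meets $b_jW\subset O$ for all $0\le t\le m_jq$. Since $K$ misses $O$, this forces $n>m_jq$. The continuum $b_j^{-1}K$ satisfies the hypotheses of the lemma, because $b_jO\subset O$. Its image by $F^{n-m_jq}$ meets $W$. By induction, $F^{n-m_jq+lq}(K)$ traverses $b_jr$ for some $0\le l\le J$. Hence $F^{n+lq}(K)$ traverses $r$.
\end{proof}

\subsection{Gates}

\begin{definition}
A pair $(U,V)$ of disjoint half-planes with $T^+\notin U$ is a \emph{gate} if the following hold for every large enough $J$, every continuum $K$ and every $n\ge0$.
\begin{itemize}
\item[(G$+$)] If $K\subset U$, all forward iterates of $K$ meet $U$, and $F^n(K)$ meets $V$, then $F^{n+4Jq}(K)$ contains a vertical of $T^{5J}r$.
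\item[(G$-$)] If $K\subset V$, all backward iterates of $K$ meet $V$, and $F^{-n}(K)$ meets $U$, then $F^{-n-4Jq}(K)$ contains a horizontal of $T^{-5J}r$.
\end{itemize}
\end{definition}

\begin{prop}\label{PropGate}
Let $\alpha,\omega\in\partial\wt S$. Suppose that $(\alpha,\omega)=(T^-,T^+)$, or that the geodesic from $\alpha$ to $\omega$ crosses $\gamma$. Then any small enough half-plane neighbourhoods $U$ of $\alpha$ and $V$ of $\omega$ form a gate.
\end{prop}

\begin{proof}
Replacing $F$ by $F^{-1}$ and $T$ by $T^{-1}$, and exchanging the coordinates of $r$, preserves our assumptions and turns (G$+$) into (G$-$). So it suffices to prove (G$+$).

There is a barrier $T^s\mathcal B(a,a')$, with $s\ge0$, that separates small neighbourhoods $U$ and $V$. In the first case take $\mathcal B(a_1,a_2)$. In the second case take $T^s\mathcal B(T^{-1},a_1)$ with $s$ large; its ends are $T^-$ and a point close to $T^+$. Choose a neighbourhood $O$ of $T^-$ such that $T^saO$ and $T^sa'O$ miss $U$. Let $W$ be given by Lemma~\ref{LemKey}.

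Let $K$ and $n$ be as in (G$+$). By Lemma~\ref{LemBarrier}, $F^n(K)$ traverses a box of the barrier. With finitely many exceptions, these boxes have their image in $T^saW$ or in $T^sa'W$. If $F^n(K)$ meets $T^saW$, then Lemma~\ref{LemKey} applies to $(T^sa)^{-1}K$. It shows that $F^{n+lq}(K)$ traverses $T^sar$ for some bounded $l\ge0$. The same holds with $a'$.

So in all cases, for some bounded $l$, the set $F^{n+lq}(K)$ traverses a box from a fixed finite part of the barrier. All these boxes lead to $T^sr$. Hence $F^{n+l'q}(K)$ traverses $T^sr$, with $l'\ge0$ bounded independently of $K$ and $n$. We conclude by \eqref{EqSync}.
\end{proof}

\begin{lemma}\label{LemGlue}
Let $(U,V)$ and $(U',V')$ be gates, and let $V_0\subset\inte V$ and $U'_0\subset\inte U'$ be compact. Let $J$ be large enough. Then all but finitely many $g\in\G_i$ with $go\in V_0$ and $g^{-1}o\in U'_0$ satisfy, for all $n\ge0$,
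\[F^n(U)\cap gV'\neq\emptyset\quad\Longrightarrow\quad T^{5J}gT^{5J}\in\cP_{n+8Jq}.\]
\end{lemma}

\begin{proof}
For a fixed $m$ and all $k\ge0$ we have $a_1T^{-k}r\xrightarrow{(k+m)q}r$. So the closure $Y$ of a suitable uniform neighbourhood of $a_1\gamma^-$ contains $B$ and meets every backward iterate of every horizontal of $r$. As $T^-\notin Y$ and $T^+\notin U'$, the set $T^{5J}Y$ misses $U'$ when $J$ is large. By \ref{P2}, all but finitely many of the elements $g$ under consideration satisfy
\[g^{-1}U\subset U'\qquad\text{and}\qquad gT^{5J}Y\subset V.\]

Suppose that $F^n(U)$ meets $gV'$, and let $\eta$ be any horizontal of $gT^{5J}r$. The continuum $g^{-1}U$ contains points of $\partial\wt S$, so all its iterates meet $U'$. By (G$+$) for $(U',V')$, the set $F^{n+4Jq}(U)$ meets $\eta$. In other words, $F^{-n-4Jq}(\eta)$ meets $U$. Moreover $\eta\subset V$, and all backward iterates of $\eta$ meet $gT^{5J}Y\subset V$. By (G$-$) for $(U,V)$, the set $F^{-n-8Jq}(\eta)$ contains a horizontal of $T^{-5J}r$. Thus $T^{-5J}r\xrightarrow{n+8Jq}gT^{5J}r$.
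\end{proof}

Fix a gate $(U_*,V_*)$ around $(T^-,T^+)$, bounded by geodesics orthogonal to $\gamma$. Apply Lemma~\ref{LemGlue} to two copies of it, with $V_0=TV_*$ and $U_0'=T^{-1}U_*$. Put $N=5J$ and $M=8Jq$, with $J$ so large that $(N-1)\ell(T)>\kappa$. Let $\Sigma$ be the set
\[\{g\in\G_i\mid go\in TV_*,\ g^{-1}o\in T^{-1}U_*\}\]
with finitely many elements removed, so that each $g\in\Sigma$ satisfies $gV_*\subset V_*$, $g^{-1}U_*\subset U_*$ (use \ref{P2}), and
\begin{equation}\label{EqAxial}
F^n(U_*)\cap gV_*\neq\emptyset\quad\Longrightarrow\quad T^NgT^N\in\cP_{n+M}.
\end{equation}

We have $T^k\in\Sigma$ for large $k$. By Lemma~\ref{LemBrouwer} there is $x\in U_*\cap\wt S$ with $F^q(x)=Tx$, and its forward orbit converges to $T^+$. So \eqref{EqAxial} gives $k_0$ and $n_0$ such that
\begin{equation}\label{EqWait}
T^{k_0}\in\cP_n\qquad\text{for all }n\ge n_0.
\end{equation}
Thus one can wait for any long enough time at the price of a bounded displacement.

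\subsection{Coding of orbit segments}

\begin{prop}\label{PropCode}
There exist $L>0$ and $m\ge n_0$ with the following property. If $w,w'\in X_i^\varepsilon$ and $[w,w']$ is $L$-covered by an orbit segment of length $n$, then there exist $a,a'\in\G_i$ such that
\[d(ao,w)\le L,\qquad d(a'o,w')\le L,\qquad a^{-1}a'\in\cP_{n+m}.\]
\end{prop}

\begin{proof}
The unit vectors based in $X_i^\varepsilon$ form a compact set modulo $\G_i$. The geodesic of each one crosses a $\G_i$-translate of $\gamma$. By Proposition~\ref{PropGate} and compactness, there exist $R>0$ and finitely many gates $(U,V)$, with compact sets $U_0\subset\inte U$ and $V_0\subset\inte V$, that have the following property. For every oriented geodesic through a point $w\in X_i^\varepsilon$, there are $e\in\G_i$ with $d(eo,w)\le R$, and one of these gates, such that:
\begin{itemize}
\item $eU_0$ contains all points that project at distance at least $R$ before $w$;
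\item $eV_0$ contains all points that project at distance at least $R$ after $w$.
\end{itemize}
Choose $J$ suitable in Lemma~\ref{LemGlue} for all pairs of these gates, and such that $m=8Jq\ge n_0$.

Suppose that $x,\dots,F^n(x)$ $R$-covers $[w,w']$. Apply the above to the geodesic from $w$ to $w'$. This gives $e$ and $(U,V)$ at $w$, and $e'$ and $(U',V')$ at $w'$. Put $g=e^{-1}e'$. We have $e^{-1}x\in U$ and $F^n(e^{-1}x)\in gV'$. If $d(w,w')$ exceeds a suitable constant, then $go\in V_0$, $g^{-1}o\in U'_0$, and $g$ is not one of the exceptions of Lemma~\ref{LemGlue}. We then take $a=eT^{-5J}$ and $a'=e'T^{5J}$. If $d(w,w')$ is at most this constant, we take $a=e$ and $a'=eT^{k_0}$, and use \eqref{EqWait}. Any large enough $L\ge R$ works.
\end{proof}

Suppose that $S_i=S$. An orbit segment with $d(x,F^nx)>2L$ $L$-covers the segment $[x,F^nx]$ shortened by $L$ at both ends. For the other orbit segments we can use \eqref{EqWait}. So there is $L'$ such that for \emph{all} $x\in\wt S$ and $n\ge0$, there exist $a,a'\in\G$ with
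\begin{equation}\label{EqFill}
d(ao,x)\le L',\qquad d(a'o,F^nx)\le L',\qquad a^{-1}a'\in\cP_{n+m}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ThSpec}]
Choose $\varepsilon$ smaller than the distance from $E$ to $\partial S_i$. Lift $\sigma_j$ to $X_i$ and apply Proposition~\ref{PropCode}, or apply \eqref{EqFill} for the last assertion. We get $g_j\in\cP_{n_j+m}$, represented in $\pi_1(S)$ by $\sigma_j$ with a path of bounded length added at each end. If $n\ge n_0+\sum_j(n_j+m)$, then $g_1\cdots g_kT^{k_0}\in\cP_n$ by \eqref{EqWait}. Lemma~\ref{LemBrouwer} gives the periodic point. It remains to enlarge $L$ and $m$.
\end{proof}

\section{Counting periodic orbits}

\subsection{The growth of a chaotic class}

We keep the notation of Section~\ref{SecSpec}. Let $\pi$ be the nearest point projection on $X_i$. Take the ball $D$ centred at $o$, and so large that $B\subset D$ and $X_i\subset\G_iD$. Put
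\[\cD^i_n=\{g\in\G_i\mid \text{there is }x\in\wt S\text{ with }\pi(x)\in D\text{ and }\pi(F^nx)\in gD\}.\]
The elements of this set satisfy $|g|\le\kappa n+C$. We have $\cP_n\subset\cD_n^i\cap\cD_n$ and $\cD^i_{n+m}\subset\cD^i_n\cD^i_m$. So $h_i=\lim\frac1n\log\#\cD^i_n$ exists, and
\begin{equation}\label{EqFekete}
\#\cD^i_n\ge e^{nh_i}\qquad\text{for all }n.
\end{equation}

\begin{prop}\label{PropGrowth}
We have $h_i>0$, and for all large $n$,
\[C^{-1}e^{nh_i}\le\#(\cP_n\cap\Sigma)\le\#\cD^i_n\le Ce^{nh_i}.\]
\end{prop}

Call a set $\mathcal A\subset\cP_n$ \emph{free} if the half-planes $gV_*$, $g\in\mathcal A$, are pairwise disjoint and contained in $V_*$. The products of $k$ elements of $\mathcal A$ are then distinct elements of $\cP_{kn}$. Letting $k\to\infty$, we get
\begin{equation}\label{EqFree}
\#\mathcal A\le e^{nh_i}\qquad\text{and}\qquad\#\mathcal A\le e^{nh(f)}.
\end{equation}

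\begin{lemma}\label{LemSigma}
We have $h_i>0$. There is $m_0$ such that $\#\cP_n\le4\,\#(\cP_{n+m_0}\cap\Sigma)+C$ for all $n$.
\end{lemma}

\begin{proof}
The element $b=a_1^{-1}$ belongs to some $\cP_j$, and $b\gamma$ crosses $\gamma$. For large $k$, the element $u=T^kbT^k$ maps $V_*$ into $V_*\setminus\{T^+\}$. For large $k'$, the half-plane $T^{k'}V_*$ misses $uV_*$. By \eqref{EqWait}, $\{u,T^{k'}\}$ is a free subset of $\cP_n$ for large $n$. So $h_i>0$.

Since $b$ fixes neither $T^-$ nor $T^+$, we can find $k\ge k_0$ such that for every $\xi\in\partial\wt S$:
\begin{itemize}
\item $s\xi\in\inte(TV_*)$ for some $s\in\{T^k,T^kb\}$;
\item $s'^{-1}\xi\in\inte(T^{-1}U_*)$ for some $s'\in\{T^k,bT^k\}$.
\end{itemize}
If $go\to\xi$ and $g^{-1}o\to\xi'$ along a sequence, then $sgs'o\to s\xi$ and $(sgs')^{-1}o\to s'^{-1}\xi'$. By compactness, for all but finitely many $g\in\G_i$, one of the four elements $sgs'$ lies in $\Sigma$. By \eqref{EqWait}, all the elements $s$ and $s'$ lie in a common $\cP_j$. Take $m_0=2j$.
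\end{proof}

For $g\in\Sigma$, let $t(g)\in\N\cup\{\infty\}$ be the first time $n\ge0$ at which $F^n(U_*)$ meets $\inte(gV_*)$. Put $\Sigma_n=\{g\in\Sigma\mid t(g)=n\}$. This set is finite by \ref{P2}, since $F^n(U_*)\cap V_*$ is a compact subset of $\wt S$. It is empty for $n=0$.

\begin{lemma}\label{LemPrefix}
Each $\Sigma_n$ has a subset $\Sigma'_n$ such that $\#\Sigma_n\le C\,\#\Sigma'_n$ and $T^N\Sigma'_nT^N$ is a free subset of $\cP_{n+M}$.
\end{lemma}

\begin{proof}
Join $g,g'\in\Sigma_n$ by an edge if $gT^NV_*$ and $g'T^NV_*$ have a common point $y$. We show that $u=g^{-1}g'$ then lies in a finite set independent of $n$. The graph therefore has bounded degree, and by \eqref{EqAxial} any maximal independent set can serve as $\Sigma'_n$.

We may assume that $|g|\le|g'|$. The segment $[g^{-1}o,g^{-1}y]$ joins $U_*$ to $V_*$. By \ref{P3}, $[o,y]$ passes at bounded distance from $go$, and likewise from $g'o$. So $g'o$ is at bounded distance from $[go,y]$, and $go$ is at bounded distance from $[o,g'o]$. Equivalently, $uo$ is at bounded distance from $[o,g^{-1}y]$, and $u^{-1}o$ is at bounded distance from $[o,g'^{-1}o]$.

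Suppose that $|u|$ is large. In the Euclidean metric, $uo$ is then close to $g^{-1}y\in T^NV_*$, and $u^{-1}o$ is close to $g'^{-1}o\in U_*$. By \ref{P2} we get $uV_*\subset T^{N-1}V_*$, that is, $g'V_*\subset gT^{N-1}V_*$. Since $t(g')=n$, the set $F^n(U_*)$ meets $gT^{N-1}V_*$. This half-plane is at distance $(N-1)\ell(T)>\kappa$ from the complement of $gV_*$. So $F^{n-1}(U_*)$ meets $\inte(gV_*)$, which contradicts $t(g)=n$.
\end{proof}

Fix $k$ such that $T^{-k}B\subset U_*$ and $T^kB\subset\inte V_*$. If $g\in\cP_n\cap\Sigma$, then $T^{-k}r\xrightarrow{n+2kq}gT^kr$, so $t(g)\le n+2kq$. Lemmas~\ref{LemSigma} and \ref{LemPrefix}, together with \eqref{EqFree}, now give
\begin{equation}\label{EqUpper}
\#\cP_n\le C+C\sum_{j\le n+C}\#\Sigma'_j\le Ce^{nh_i}.
\end{equation}

Next we compare $\cD^i_n$ with the sets $\cP_j$. The difference comes from orbits that begin or end by winding around $\partial S_i$. Let $L$ and $m$ be given by Proposition~\ref{PropCode}.

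\begin{lemma}\label{LemDecomp}
For all $n\ge1$, we have $\displaystyle\#\cD^i_n\le Cn^2+C\sum_{j=0}^n(j+1)\,\#\cP_{n-j+m}$.
\end{lemma}

\begin{proof}
Let $C_0$ be a large constant. Call $a\in\G_i$ \emph{peripheral} if $|a|\le C_0$, or if $o$ and $ao$ are within $C_0$ of a common component of $\partial X_i$. Only finitely many components come within $C_0$ of $o$. So the number of peripheral elements with $s\le|a|\le s+1$ is bounded independently of $s$.

Let $g\in\cD^i_n$, let $x$ be as in the definition of $\cD_n^i$, and let $y=F^n(x)$. Discard finitely many $g$. By \ref{P3}, $[x,y]$ then contains a segment $[x',y']$ with the same orientation, such that $d(x,x')\ge L$, $d(y',y)\ge L$, $d(x',o)\le C$ and $d(y',go)\le C$. By convexity, $[x',y']$ stays at bounded distance from $X_i$. A subinterval that avoids $X_i^\varepsilon$ lies in the $\varepsilon$-neighbourhood of a single component of $\wt S\setminus X_i$. It therefore stays at bounded distance from a single component of $\partial X_i$.

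If $[x',y']$ meets $X_i^\varepsilon$ in at most one point, then $g$ is a product of two peripheral elements of length $O(n)$. This gives $O(n^2)$ possibilities.

Otherwise let $w\ne w'$ be the first and last points of $[x',y']\cap X_i^\varepsilon$. Put $j=\lfloor d(x',w)/\kappa\rfloor$ and $j'=\lfloor d(w',y')/\kappa\rfloor$, so that $j+j'\le n$. Orthogonal projection is $1$-Lipschitz, so the orbit segment from $F^j(x)$ to $F^{n-j'}(x)$ still $L$-covers $[w,w']$. With $a,a'$ given by Proposition~\ref{PropCode}, we write
\[g=a\cdot(a^{-1}a')\cdot(a'^{-1}g).\]
The middle factor lies in $\cP_{n-j-j'+m}$. The outer factors are peripheral, of lengths $\kappa j+O(1)$ and $\kappa j'+O(1)$. Summing over $(j,j')$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropGrowth}]
The upper bound follows from Lemma~\ref{LemDecomp} and \eqref{EqUpper}, because $h_i>0$. By \eqref{EqUpper} again, there is $j_0$ such that the terms with $j\ge j_0$ in Lemma~\ref{LemDecomp} contribute at most $e^{nh_i}/2$. In view of \eqref{EqFekete}, for large $n$ some $j<j_0$ satisfies $\#\cP_{n-j+m}\ge C^{-1}e^{nh_i}$. By \eqref{EqWait}, $\cP_{n-j+m}T^{k_0}\subset\cP_{n+m+n_0}$. We conclude with Lemma~\ref{LemSigma}.
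\end{proof}

\subsection{Conjugacy classes}

Let $N^i_n$ be the number of conjugacy classes of $\G$ that contain an element $g\in\G_i\setminus\{1\}$ such that $F^n(x)=gx$ for some $x\in\wt S$. Such an element satisfies $\ell(g)\le\kappa n$.

\begin{prop}\label{PropConj}
For all large $n$, we have $C^{-1}e^{nh_i}/n\le N_n^i\le Ce^{nh_i}/n$.
\end{prop}

\begin{proof}
By Lemma~\ref{LemBrouwer}, the class of each $g\in\cP_n\cap\Sigma$ is counted in $N_n^i$. We have $g^-\in U_*$ and $g^+\in V_*$, so the axis of $g$ meets a fixed ball. A conjugacy class of translation length $\ell$ contains at most $C\ell$ elements whose axis meets this ball. The lower bound follows from Proposition~\ref{PropGrowth}.

Now suppose that $F^n(x)=gx$, with $g\in\G_i\setminus\{1\}$. Let $g_0$ generate the centralizer of $g$ in $\G$. For $0\le j\le n$, choose $c_j\in\G_i$ such that $\pi(F^jx)\in c_jD$, with $c_n=gc_0$. The point $c_j^{-1}F^j(x)$ shows that $c_j^{-1}gc_j\in\cD^i_n$.

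The distances $d(c_jo,c_{j+1}o)$ are bounded. So the projections of the points $c_jo$ on the axis of $g$, taken modulo $g_0$, are $C$-dense in a circle of length $\ell(g_0)$. If $c_j^{-1}gc_j=c_k^{-1}gc_k$, then $c_k\in\langle g_0\rangle c_j$, and the two points of the circle coincide. Hence the class of $g$ contains at least $\ell(g_0)/C$ elements of $\cD_n^i$.

By Proposition~\ref{PropGrowth}, at most $Ce^{nh_i}/n$ classes satisfy $\ell(g_0)\ge nh_i/2$. By \ref{P4} and the bound $\ell(g)\le\kappa n$, there are at most $Cne^{nh_i/2}$ other classes.
\end{proof}

\subsection{The rotational entropy}

An arbitrary orbit may visit several classes, or none. The next statement shows that this creates no additional exponential growth.

\begin{prop}\label{PropMax}
For every $f\in\Homeo_0(S)$, we have $h(f)=\max_{i\in I_{\mathrm h}}h_i$, where the maximum is $0$ if $I_{\mathrm h}$ is empty.
\end{prop}

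\begin{proof}
Call this maximum $h'$. We have $h(f)\ge h'$ by Proposition~\ref{PropGrowth}, since $\cP_n\subset\cD_n$. Conversely, fix $\delta>0$. Let $A_k$ be the set of $g\in\cD_k$ that satisfy one of the following conditions:
\begin{itemize}
\item $|g|\le\delta k$;
\item $o$ and $go$ are within $\delta k$ of a common lift of a simple geodesic;
\item $o$ and $go$ are within $\delta k$ of a common translate of some $X_i$.
\end{itemize}
In the last two cases we can write $g=cuc'$ with $|c|,|c'|\le\delta k+C$. In the second case $u$ takes polynomially many values, by \ref{P4}. In the third case we can take $u\in\cD^i_k$: project a point $x\in D\cap F^{-k}(gD)$ and its image $F^k(x)$ on the translate of $X_i$. So $\#A_k\le e^{(h'+3\delta)k}$ for all $k\ge k_1$, where $k_1$ can be taken as large as we wish.

Let $O_k$ be the set of $z\in S$ such that $g\in A_k$ whenever a lift $x\in D$ of $z$ satisfies $F^k(x)\in gD$. Its complement is a finite union of compact sets, so it is open. By Theorem~\ref{ThClasses}, $\bigcup_{k\ge k_1}O_k$ has full measure for every ergodic measure, hence for every invariant probability measure. These measures form a compact set, on which the mass of an open set is lower semicontinuous. So there is $k_2$ such that $O=\bigcup_{k_1\le k\le k_2}O_k$ has mass greater than $1-1/k_1$ for all of them. Taking limits of empirical measures, we see that for large $n$, every orbit segment of length $n$ has at most $n/k_1$ points outside $O$.

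Cut such an orbit segment from left to right as follows. If the current point lies in some $O_k$ with $k_1\le k\le k_2$, and at least $k_2$ steps remain, take a block of $k$ steps. Otherwise take a single step. There are at most $n/k_1$ blocks, and at most $n/k_1+k_2$ single steps. If $k_1$ and then $n$ are large, there are at most $e^{\delta n}$ possible sets of cutting times.

Each $g\in\cD_n$ is thus a product, with one factor in $A_k$ for each block of length $k$ and one factor in $\cD_1$ for each single step. Therefore
\[\#\cD_n\le e^{\delta n}\,(\#\cD_1)^{n/k_1+k_2}\,e^{(h'+3\delta)n}.\]
Let $n\to\infty$, then $k_1\to\infty$, then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThCount}]
By Theorem~\ref{ThClasses}(2), the non-contractible periodic orbits outside the chaotic classes follow finitely many closed geodesics. They contribute $O(n)$ classes to $N_n(f)$. Hence
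\[\max_iN_n^i\le N_n(f)\le\sum_iN_n^i+O(n),\]
and the theorem follows from Propositions~\ref{PropGrowth}, \ref{PropConj} and \ref{PropMax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThCont}]
Since $D$ is compact, for each $n$ we have $\cD_n(f')\subset\cD_n(f)$ when $f'$ is close to $f$. By \eqref{EqDefH}, $h$ is upper semicontinuous.

For lower semicontinuity we may assume that $h(f)=h_i>0$. Fix $n$, and consider the finite set $\Sigma'_n$ associated with $f$. If $f'\in\cU$ is close enough to $f$, then $F'^n(U_*)$ still meets $gV_*$ for every $g\in\Sigma'_n$. Implication \eqref{EqAxial} holds throughout $\cU$, so $T^N\Sigma'_nT^N$ is a free subset of $\cP_{n+M}(f')$. The second inequality of \eqref{EqFree}, applied to $f'$, gives
\[h(f')\ge\frac{\log\#\Sigma'_n}{n+M}.\]
By \eqref{EqUpper} and Proposition~\ref{PropGrowth}, the upper limit of the right-hand side as $n\to\infty$ is $h_i$. So $h$ is lower semicontinuous at $f$.

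The last assertion is Manning's argument \cite{Man}. If $\delta$ is small, two orbit segments that stay $\delta$-close in $S$ have lifts that stay $\delta$-close in $\wt S$. So $\#\cD_n$ is at most a constant times the cardinality of any $(n+1,\delta)$-spanning set.
\end{proof}

\section{Periods of rational rotation vectors}

\subsection{Realization}

\begin{proof}[Proof of Theorem~\ref{ThPeriods}(1)]
A proper subsurface bounded by closed geodesics does not carry all of $H_1(S,\R)$. So Theorem~\ref{ThClasses}(5) gives $i$ such that $S_i=S$. We use the notation of Section~\ref{SecSpec} for this class. Put $b=1+\dim H_1(S,\R)$ and $m_1=bm+n_0$, with $m$ as in \eqref{EqFill}.

\emph{Step 1. There is $C_1$ such that for all $\rho\in\rot(f)$ and $n\ge1$, some $g\in\cP_{n+m_1}$ satisfies $\|[g]-n\rho\|\le C_1$.}

Take $x\in\wt S$ and $n'\ge n$ such that $\|(\Psi(F^{n'}x)-\Psi(x))/n'-\rho\|\le1/n$. For $t\in[j,j+1)$, put $\psi(t)=\Psi(F^{j+1}x)-\Psi(F^jx)$. We use a theorem of Stromquist and Woodall \cite{SW}: given $b$ atomless probability measures on an interval and $\lambda\in[0,1]$, some union of at most $b$ intervals has mass $\lambda$ for each of them. Apply it on $[0,n']$, with $\lambda=n/n'$. The measures are, after normalization, Lebesgue measure and those whose densities are the coordinates of $\psi$ plus a large constant. We get at most $b$ disjoint intervals of total length $n$, over which the integral of $\psi$ is within $1$ of $n\rho$.

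Shrink these intervals to have integer endpoints, discarding those that contain no integer. This changes the integral by a bounded amount. Apply \eqref{EqFill} to the corresponding orbit segments and multiply the resulting elements. The product lies in $\cP_j$ for some $j\le n+bm$, and its homology class is at bounded distance from $n\rho$. Multiply it by $T^{k_0}$ and use \eqref{EqWait}.

\emph{Step 2. There exist $m_2\in\N$ and $u\in H_1(S,\Z)$ such that each $p\in H_1(S,\Z)$ with $\|p-u\|\le C_1$ is the class of an element of $\cP_{m_2}$.}

The projection of $\gamma$ fills $S$, so the union of the translates of $\gamma$ is connected. Hence the elements $c$ such that $c\gamma$ crosses $\gamma$ generate $\G$. By Lemma~\ref{LemTurn}, the semigroup $\cP=\bigcup_j\cP_j$ generates $\G$ as a group. So each of the finitely many integral classes $e$ with $\|e\|\le C_1$ can be written $[g_e]-[g'_e]$, with $g_e,g'_e\in\cP$. The classes $e+\sum_{e'}[g'_{e'}]$ are then all represented in $\cP$. By \eqref{EqWait}, we can take $u=k_0[T]+\sum_{e'}[g'_{e'}]$ and any large $m_2$.

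\emph{Conclusion.} Put $m_3=m_1+m_2$, and suppose that $B(p,C)\subset n\rot(f)$ with $C$ large. As $\rot(f)$ is bounded, we have $n>2m_3$ and $\|p\|=O(n)$. Put $\rho=(p-u)/(n-m_3)$. Then $n\rho-p=(m_3p-nu)/(n-m_3)$ is bounded independently of $p$, $n$ and $C$. So $\rho\in\rot(f)$ if $C$ is large enough. Step 1 gives $g\in\cP_{n-m_2}$ with $\|[g]-(p-u)\|\le C_1$. Step 2 gives $g'\in\cP_{m_2}$ with $[g']=p-[g]$. Apply Lemma~\ref{LemBrouwer} to $gg'\in\cP_n$.

For the last assertion, let $n$ be the least multiple of $q$ that is at least $C/d(p/q,\partial\rot(f))$, and apply the result to the class $np/q$.
\end{proof}

\subsection{An example with long periods}

\begin{proof}[Proof of Theorem~\ref{ThPeriods}(2)]
Take disjoint annuli $A_1,A_2\subset S$, with coordinates $(x,y)\in\R/\Z\times[-1,1]$. Choose them so that the classes $e_1,e_2$ of their cores are part of a basis of $H_1(S,\Z)$. Let $\Delta_j\subset A_j$ be the disc $\{|x|\le0.3\}$.

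\emph{A slow map with a filling class.} Choose finitely many simple closed geodesics whose union is connected and whose classes span $H_1(S,\R)$. Represent each of them twice, with opposite orientations, by simple curves that avoid $\Delta_1\cup\Delta_2$. Put these curves and the two cores in general position. On each curve, take a small positive rational rotation, and one of its orbits that avoids the other curves and the cores. Extend this rotation to a homeomorphism close to the identity, supported in a thin annulus that misses $\Delta_1\cup\Delta_2$ and the other chosen orbits.

Let $f_0$ be the composition of these maps. It is the identity on $\Delta_1\cup\Delta_2$, and the chosen orbits are periodic for it. We take the rotations so small that $f_0$ maps $\{|y|\le1/2\}\subset A_j$ into $A_j$, and that its lift $F_0$ changes the lifted coordinate $x$ there by less than $0.2$. Fix $0<\delta\le1/2$ such that the annuli $A'_j=\{|y|\le\delta\}\subset A_j$ miss the chosen orbits.

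\emph{Two fast Denjoy sets.} Let $\varphi:\R\to\R$ lift a Denjoy homeomorphism whose minimal set lies in $[-0.1,0.1]$ modulo $1$. Let $\theta$ be its irrational translation number. There is a continuous nondecreasing map $H:\R\to\R$, constant on $[0.1,0.9]$, such that $H(x+1)=H(x)+1$ and $H\circ\varphi=H+\theta$. Extend $H(x)\bmod1$ from $A_1\cup A_2$ to a continuous map $S\to\R/\Z$, and lift it to $\Phi:\wt S\to\R$. Then $\Phi(gz)=\Phi(z)+\chi([g])$, where $\chi\in H^1(S,\Z)$ satisfies $\chi(e_1)=\chi(e_2)=1$. By construction, $\Phi\circ F_0=\Phi$ above $A'_1\cup A'_2$.

Adding an integer to $\varphi$ does not change $H$. So we may assume that $\theta\ge1+\max|\Phi\circ F_0-\Phi|$. Let $f_1\in\Homeo_0(S)$ be the identity outside $A_1'\cup A_2'$, and be given on each $A'_j$ by the lift
\[(x,y)\mapsto\Big(\big(1-\tfrac{|y|}{\delta}\big)\varphi(x)+\tfrac{|y|}{\delta}\,x,\ y\Big).\]
Put $f=f_0\circ f_1$. Since $H$ is nondecreasing and $\varphi(x)>x$, we get
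\begin{equation}\label{EqDefect}
\Phi\circ F-\Phi\le\theta\ \text{ above }A'_1\cup A'_2,\qquad\Phi\circ F-\Phi\le\theta-1\ \text{ elsewhere}.
\end{equation}

The chosen periodic orbits and the two Denjoy sets are invariant under $f$. Their tracking geodesics have a connected union, so their measures lie in one chaotic class $\cl_i$. The convex set $\overline{\rho_i}$ contains a neighbourhood of $0$, and contains $\theta e_1$ and $\theta e_2$. By \eqref{EqDefect}, $\rot(f)\subset\{\chi\le\theta\}$. So for $0<t<\theta/2$, the vector $t(e_1+e_2)$ lies in $\inte\overline{\rho_i}=\inte\rho_i$, and its distance to $\partial\rot(f)$ is comparable to $\theta-2t$.

Consider a periodic orbit of period $n$ with this rotation vector. Since $f(A'_j)\subset A_j$, an orbit that stays in $A'_1\cup A'_2$ stays in one annulus, and has its rotation vector in $\R e_1$ or $\R e_2$. So our orbit visits the complement of $A'_1\cup A'_2$. Summing \eqref{EqDefect} along it gives $2tn\le n\theta-1$, that is,
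\[n\ge\frac1{\theta-2t}.\]
As $\theta$ is irrational, there are positive integers $s_k,q_k$ such that $q_k\theta-2s_k$ is positive and tends to $0$. The vectors $p_k/q_k$, with $p_k=s_k(e_1+e_2)$, have the required properties.
\end{proof}

\end{document}
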